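\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\OO{\mathcal O}
\def\LL{\mathcal L}
\def\RR{\mathcal R}
\def\VV{\mathcal V}
\def\HH{\mathcal H}
\def\DD{\mathscr D}
\def\dR{\mathrm{dR}}
\def\op{\mathrm{op}}
\def\pr{\mathrm{pr}}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Reconstruction from DG-modules over the de Rham algebra]{Reconstruction of a variety from DG-modules over its de Rham DG-algebra}
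\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be smooth projective complex varieties with equivalent categories of coherent DG-modules over their de Rham DG-algebras, that is, with equivalent derived categories of coherent $\DD$-modules. Assume that the fundamental group of $X$ is finite. We prove that the cotangent bundles of $X$ and $Y$ are related by a birational symplectomorphism whose graph is proper over both. It follows that $X$ and $Y$ are stably birational and have equal Hodge numbers. If $X$ is not uniruled, then $X$ and $Y$ are isomorphic, as conjectured by Orlov.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth connected projective variety over $\CC$, and let $\Omega_X$ be its de Rham DG-algebra. Positselski identified the absolute derived category of coherent $\Omega_X$-modules with the bounded derived category of coherent $\DD_X$-modules~\cite{Po}, and Rybakov showed that this identification respects tensor products, direct images and inverse images~\cite{Ry}. In this paper we ask what the category remembers about $X$ when these operations are forgotten. We call $X$ and $Y$ \emph{partners} if their categories are equivalent. Orlov conjectured that partners are isomorphic (see~\cite{Fa,Ti}). The conjecture needs a correction for uniruled varieties: by the Radon transforms of~\cite{Ya}, the varieties of flags of types $(1,2)$ and $(1,3)$ in $\CC^4$ are partners. We prove that for varieties with finite fundamental group there are no other exceptions. In fact we need only the following condition:
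$$\text{no nonzero class in $\NS(X)_\QQ$ vanishes on $\pi_2(X)$.}\eqno(*)$$
It holds if $\pi_1(X)$ is finite, and more generally if $H^2(\pi_1(X),\QQ)=0$. It also holds if rational curves span the space of numerical classes of curves.

\begin{thm*}
Let $X$ and $Y$ be partners, and suppose that $X$ satisfies $(*)$.
\begin{enumerate}
\item There is a birational symplectomorphism $T^*X\dashrightarrow T^*Y$ such that the closure of its graph is proper over $T^*X$ and over $T^*Y$.
\item The varieties $X$ and $Y$ are stably birational, and their Hodge numbers are equal.
\item If $X$ is not uniruled, then $X\cong Y$.
\end{enumerate}
\end{thm*}

For example, every simply connected variety with trivial canonical class is determined by its $\Omega$-modules. The corresponding statement for coherent sheaves fails already for K3 surfaces.

Orlov's conjecture is known for abelian varieties~\cite{Fa}; for curves see~\cite{BW}. The closest result to~(1) is due to Tikaradze~\cite{Ti}: smooth affine varieties with Morita equivalent rings of differential operators have symplectomorphic cotangent bundles. Following~\cite{BK,Ti}, we reduce modulo a large prime $p$, where $\DD_X$ is an Azumaya algebra on the cotangent bundle. For projective varieties there is a new difficulty. An equivalence may take a general point of $T^*X$ to a complex with support of positive dimension, and then there is no evident bound for the degree of this support as $p$ grows. Such equivalences exist: on an abelian variety, conjugate the twist by an ample line bundle on the dual variety by the Fourier transform of~\cite{La,Ro}.

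We exclude them in two steps. In sections~\ref{lifting} and~\ref{cohomology} we show that the image of the $p$-th power of a line bundle lifts to a projectively flat complex in characteristic zero. For arbitrary partners this gives a birational conformal map of N\'eron--Severi spaces, and $(*)$ forces this map to be linear. Thus the image of a point has the Chern character of a point. Its cohomology sheaves could still be large and cancel each other. In section~\ref{reconstruction} we show that such a cancellation produces a covering family of complete subvarieties of $T^*X$ in characteristic zero, and in section~\ref{complete} we show that this contradicts~$(*)$. We do not treat varieties that violate $(*)$, and we do not list the partners of a uniruled variety.

\section{Kernels and their reduction modulo $p$}
\subsection{Kernels.}\label{kernels}
Denote by $\D(X)$ the derived DG-category of quasi-coherent left $\DD_X$-modules. It is the coderived category of $\Omega_X$-modules, and its compact objects are the coherent ones~\cite[Appendix B]{Po}. We use the language of $\DD$-modules from now on. The bounded derived category of an abelian category has a unique enhancement~\cite{CNS}. Thus for partners $X$ and $Y$ there is a $\CC$-linear equivalence of DG-categories $\Phi:\D(X)\to\D(Y)$. We fix it, and put $n=\dim X>0$.

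For a smooth scheme over any ring, $\DD_X$ means the sheaf of crystalline differential operators. A \emph{kernel} is a bounded complex $K$ of coherent $\DD_X^\op\boxtimes\DD_Y$-modules. It defines the functor
$$\Phi_K(N)=R\pr_{Y*}(K\otimes^L_{\DD_X}N),$$
and kernels are composed by the same formula. De Rham cohomology acts on every complex of $\DD$-modules, since $H^\bullet_\dR(X)=\Ext^\bullet_{\DD_X}(\OO_X,\OO_X)$.

\begin{lemma*}
We have $\Phi\cong\Phi_K$ for a kernel $K$ with the following properties.
\begin{enumerate}
\item The cohomology modules $K^i$ are coherent over $\OO_X\boxtimes\DD_Y$ and over $\DD_X^\op\boxtimes\OO_Y$.
\item The maps $H^\bullet_\dR(X)\to\Ext^\bullet(K,K)\leftarrow H^\bullet_\dR(Y)$ are isomorphisms. In particular, $\dim Y=n$.
\end{enumerate}
\end{lemma*}
\proof
Continuous functors from $\D(X)$ to $\D(Y)$ correspond to objects of $\D(X\times Y)$, see~\cite{BN}. Composition with $K$ on either side is an equivalence of such categories, and it takes the kernel of the identity functor of $X$, respectively $Y$, to $K$. Hence $K$ is compact, and (2) follows from Kashiwara's theorem for the diagonal.

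For a line bundle $\LL$ on $X$ the complex $R\pr_{Y*}(K\otimes\LL)=\Phi(\DD_X\otimes\LL)$ is coherent over $\DD_Y$. The structure sheaf of the diagonal lies in the thick subcategory generated by the sheaves $\LL'\boxtimes\LL$. Therefore $K$, as a complex of $\OO_X\boxtimes\DD_Y$-modules, lies in the thick subcategory generated by $\LL'\boxtimes\Phi(\DD_X\otimes\LL)$. This is the first half of (1). The transposed kernel is invertible too, which gives the second half.
\qed

We denote the kernel of $\Phi^{-1}$ by $K'$.

\subsection{Spreading out.}\label{spread}
Choose a smooth finitely generated $\ZZ$-algebra $R\subset\CC$ over which $X$, $Y$, $K$, $K'$ and line bundles generating $\NS(X)$ and $\NS(Y)$ are defined. We enlarge $R$ finitely many times without further notice. In what follows $k=\overline{\mathbb F}_p$, and the subscript $k$ denotes base change along an arbitrary homomorphism $R\to k$. By generic flatness for good filtrations, the cohomology modules, characteristic varieties and characteristic cycles of a given coherent complex commute with this base change. So do its sheaves $\mathscr Ext^j(-,\DD)$, see~\cite[Section~3]{Bi}.

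Property (1) of Lemma~\ref{kernels} holds over $R$, since locally it says that the derivatives of finitely many generators lie in their span over a subring. As $X$ and $Y$ are projective, composition with $K$ or $K'$ preserves coherence over $R$; it is enough to check this on induced modules. Hence the isomorphisms which express that $K$ and $K'$ are inverse spread out, and $K_k$ defines an equivalence. We denote it by $\Phi$ again. We may also assume that de Rham cohomology is free and commutes with base change, and that there are bases $\alpha_j$ of $H^\bullet_\dR(X_R)$ and $\beta_j$ of $H^\bullet_\dR(Y_R)$ which act equally on $K_R$. Then for any complex $N$ over $k$ we have, up to signs,
\begin{equation}\label{action}
\Phi(\alpha_j\cdot\mathrm{id}_N)=\beta_j\cdot\mathrm{id}_{\Phi(N)}.
\end{equation}

\subsection{Supports.}\label{supports}
The sheaf $\DD_{X_k}$ is an Azumaya algebra of rank $p^{2n}$ on the Frobenius twist of $T^*X_k$~\cite[2.2.3]{BMR}. We identify the twist with $T^*X_k$ as an abstract scheme. Thus a coherent complex $N$ has a closed support $\supp N\subset T^*X_k$, which is complete if and only if $N$ is coherent over $\OO$. For a closed point $z$ let $\delta_z$ be the simple module supported at $z$.

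For $W\subset M\times M'$ and $B\subset M$ we write $W(B)=\pr_2(W\cap(B\times M'))$. Let $E$ be a kernel over $k$ with support $W\subset T^*X_k\times T^*Y_k$. After an \'etale local splitting of $\DD_{X_k}$, the complex $\Phi_E(\delta_z)$ becomes the derived fibre of $E$ at $z$. Therefore
\begin{equation}\label{fibre}
\supp\Phi_E(\delta_z)=W(z),
\end{equation}
and if $E$ is a module, then by generic flatness $\Phi_E(\delta_z)$ is a module for general $z$. Since the tensor product is linear over the centres, $\supp\Phi_E(N)\subset W(\supp N)$ whenever $\supp N$ is complete. By Lemma~\ref{kernels}(1), the support of $K_k$ is finite over $X_k\times T^*Y_k$ and over $T^*X_k\times Y_k$. Hence it is proper over both cotangent bundles.

\subsection{Supports and characteristic varieties.}\label{limits}
For a closed subset $W$ of a cotangent bundle, let $W^\infty$ be the limit of $tW$ as $t\to0$. It is defined by the leading terms of the equations of $W$. If $W$ is irreducible, then $W^\infty$ has pure dimension $\dim W$. The next lemma is essentially contained in~\cite{Bi}.

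\begin{lemma*}
Let $N$ be a coherent $\DD_Z$-module on a smooth projective complex variety $Z$ of dimension $m$.
\begin{enumerate}
\item The reduction $\Ch(N)_k$ of the characteristic variety equals $(\supp N_k)^\infty$.
\item If $N$ is holonomic, then the components of $\supp N_k$ are Lagrangian, and the degrees of their closures in $\PP(T^*Z\oplus\OO)_k$ are bounded independently of $R\to k$.
\end{enumerate}
\end{lemma*}
\proof
A good filtration of $N_k$ is also good over the centre, and the graded ring of the centre consists of the $p$-th powers in $\mathrm{gr}\,\DD_{Z_k}$. This gives (1). The first assertion of (2) is the main theorem of~\cite{Bi}. Under scaling, the cycle of $N_k$ over the centre specializes to the cycle of $\mathrm{gr}\,N_k$ over the ring of $p$-th powers, and no components appear at infinity. The latter cycle is $p^m$ times the characteristic cycle. All multiplicities of the former are divisible by $p^m$, by the Azumaya property. Thus the degrees are bounded by the degree of the characteristic cycle.
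\qed

\section{Lifting to characteristic zero}\label{lifting}
Let $\Lambda$ be the ring of Witt vectors of $k$, embedded in $\CC$, and put $\Lambda_m=\Lambda/p^m$. In this section $Y_\Lambda$ is a smooth projective $\Lambda$-scheme with connected complex fibre $Y$ and reductions $Y_m$. We identify the $\ell$-adic cohomology of $Y$ and $Y_k$. Lifting of rigid connections was used in a different setting in~\cite{EG}. Our complexes need not lift together with their connections, so we use the familiar device of lifting the endomorphism algebra.

\subsection{Obstructions.}\label{obstructions}
Let $\mathcal C_m$ be the derived $\infty$-category of bounded above complexes of quasi-coherent $\DD$-modules, or of $\OO$-modules, on $Y_m$, with the tensor product over $\OO$. We recall three facts. An omitted subscript $m$ means reduction modulo $p$.
\begin{enumerate}
\item Let $A_m$ be an associative algebra in $\mathcal C_m$, and let $J$ be the fibre of the multiplication $A\otimes A\to A$. The obstruction to lifting $A_m$ to an algebra in $\mathcal C_{m+1}$ lies in $\Ext^2_{A\otimes A^\op}(J,A)$.
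\item Given a lift $A_{m+1}$, the obstruction to lifting an $A_m$-module $V_m$ lies in $\Ext^2_A(V,V)$, and $\Ext^1_A(V,V)$ acts transitively on the lifts. Both are compatible with forgetting the action of the algebra.
\item For a perfect complex of $\OO$-modules, the trace takes the obstruction class and the action of $\Ext^1$ to those for its determinant~\cite{LO}.
\end{enumerate}
For (1) and (2) see~\cite[7.3, 7.4]{HA} and~\cite[16.2]{SAG}. Briefly, $\Lambda_{m+1}$ is the fibre product of two maps $\Lambda_m\to\Lambda_m\oplus k[1]$, and $\mathcal C_{m+1}$ is the corresponding fibre product of categories. A lift of $A_m$ is an isomorphism between its two base changes. They are square-zero extensions of $A_m$ by $A[1]$, and such extensions are classified by the group in (1). Modules are treated in the same way.

\begin{thm}\label{lift}
Let $V$ be a bounded complex of $\DD_{Y_k}$-modules with $\OO$-coherent cohomology. Suppose that its rank $r$ is prime to $p$, that the line bundle $\det V$ lifts to $Y_\Lambda$, and that the map $H^\bullet_\dR(Y_k)\to\Ext^\bullet_\DD(V,V)$ is an isomorphism. Then $\ch V=re^c$, where $c\in H^2(Y,\QQ)$ takes integral values on $\pi_2(Y)$.
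\end{thm}
\proof
The complex $V$ is perfect over $\OO$, and $A=V\otimes V^\vee$ is an algebra in the category of $\DD$-modules. Since $r$ is invertible, $\OO$ is a direct summand of $A$. By Morita theory, $N\mapsto V\otimes N\otimes V^\vee$ is an equivalence from $\DD$-modules to $A$-bimodules, and it takes $\OO$ to $A$. Therefore the map
$$\Ext^\bullet_{A\otimes A^\op}(A,A)\to\Ext^\bullet_{A\otimes A^\op}(A\otimes A,A)$$
is the map $H^\bullet_\dR(Y_k)\to\Ext^\bullet_\DD(V,V)$. By assumption, $\Ext^\bullet_{A\otimes A^\op}(J,A)=0$. We get a compatible system of algebras $A_m$ in the categories of $\DD_{Y_m}$-modules.

Now forget the action of $\DD$, and let $\LL$ be a lift of $\det V$. We construct compatible $A_m$-modules $V_m$ which lift $V$, together with isomorphisms $\det V_m\cong\LL_{|Y_m}$. The obstruction $o$ to lifting $V_m$ lies in $\Ext^2_A(V,V)=H^2(Y_k,\OO)$. The obstruction to lifting the underlying perfect complex is $o\cdot\mathrm{id}_V$. Its trace $ro$ vanishes, because $\det V_m$ lifts. Hence $o=0$. A change of the lift by $h\in H^1(Y_k,\OO)$ changes the determinant by $rh$, so we can arrange that $\det V_{m+1}\cong\LL_{|Y_{m+1}}$. By Nakayama's lemma, the maps $A_m\to V_m\otimes V_m^\vee$ are isomorphisms.

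By the existence theorem for perfect complexes~\cite[3.6]{Li}, the $V_m$ come from a perfect complex $\VV$ on $Y_\Lambda$. Put $\mathcal A=\VV\otimes\VV^\vee$. The $p$-adic completion of the cohomology sheaf $H^j(\mathcal A)$ is $\varprojlim H^j(A_m)$. Thus these completions carry integrable connections, and the multiplication is horizontal. A connection is a splitting of a sequence of coherent sheaves, so these connections are algebraic.

It follows that the sheaves $H^j(\mathcal A_\CC)$ are locally free. Then the total dimension of the cohomology of the fibres of $\VV_\CC$ is constant, and the sheaves $\HH^j=H^j(\VV_\CC)$ are locally free as well. Put $\HH=\oplus_j\HH^j$. We have obtained a flat connection on the graded algebra $\HH\otimes\HH^\vee$ which acts by derivations. The projectors onto the $\HH^j$ are central idempotents of the degree zero part, so they are horizontal. Hence every $\HH^j$ is projectively flat, and every $\HH^i\otimes\HH^{j\vee}$ is flat. This means that $\ch\HH^j=\mathrm{rk}(\HH^j)e^c$ for a class $c$ independent of $j$, and $\ch V=re^c$. The pullback of a projectively flat bundle to a $2$-sphere is a sum of copies of one line bundle. Thus $c$ is integral on spheres.
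\qed

\section{Action on cohomology}\label{cohomology}
\subsection{}\label{u}
We return to the equivalence $\Phi$. Any homomorphism $R\to k$ lifts to an embedding $R\subset\Lambda$: take algebraically independent lifts of \'etale coordinates. The inclusion $R\subset\CC$ then extends to $\Lambda$. Thus section~\ref{lifting} applies to $X$ and $Y$.

The Spencer complex of a good filtration gives a finite resolution of each $\DD_X^\op\boxtimes\OO_Y$-module $K_R^i$ by modules induced from coherent sheaves on $(X\times Y)_R$. Let $\kappa\in K_0((X\times Y)_R)$ be the alternating sum of all these sheaves. For an $\OO$-coherent complex $N$ over $k$ or over $\CC$, the complex $\Phi(N)$ is $\OO$-coherent, and
\begin{equation}\label{class}
[\Phi(N)]=\pr_{Y*}(\kappa\cdot\pr_X^*[N])
\end{equation}
in the Grothendieck group of coherent sheaves. By the Riemann--Roch theorem, $\ch\Phi(N)=u(\ch N)$ for a linear map $u:H^\bullet(X,\QQ)\to H^\bullet(Y,\QQ)$ which does not depend on $p$. Define $u'$ in the same way for $\Phi^{-1}$.

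Let $\LL$ be a line bundle on $X_R$ with class $a\in\NS(X)$. The bundle $\LL_k^p$ is a Frobenius pullback, and so has a canonical integrable connection. From $\Phi^{-1}\Phi(\LL_k^p)\cong\LL_k^p$ we get $u'u(e^{pa})=e^{pa}$. Both sides are polynomial in $a$, therefore
\begin{equation}\label{inverse}
u'u(e^a)=e^a\quad\text{for all }a\in\NS(X)_\QQ.
\end{equation}
Let $P(a)$ and $P(a)c(a)$ be the components of $u(e^a)$ in $H^0$ and $H^2$. Over $\CC$ the cohomology sheaves of $\Phi(\OO_X)$ are flat bundles, so $u(1)=P(0)$. By~\eqref{inverse}, $P(0)\neq0$. Thus $P$ is a nonzero polynomial, and $c:\NS(X)_\QQ\dashrightarrow\NS(Y)_\QQ$ is a rational map with $c(0)=0$. Define $P'$ and $c'$ using $u'$. Put $q_X(a)=\int_Xa^n$.

The following result holds for arbitrary partners.

\begin{thm}\label{conformal}
\begin{enumerate}
\item We have $u(e^a)=P(a)e^{c(a)}$.
\item For large $p$ and every $a\in\NS(X)$, the class $c(pa)$ is defined and takes integral values on $\pi_2(Y)$.
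\item The map $c$ is birational with inverse $c'$, and $P(a)P'(c(a))=1$.
\item There is a constant $\gamma\ne0$ such that
$$P(a)P(b)\,q_Y(c(a)-c(b))=\gamma\,q_X(a-b).$$
\end{enumerate}
\end{thm}
\proof
Invert in $R$ the number $P(0)$ and the denominators of $P$. We apply Theorem~\ref{lift} to $V=\Phi(\LL_k^p)$. Its rank $P(pa)$ is congruent to $P(0)$ modulo $p$. Its determinant lifts by~\eqref{class}. The map $H^\bullet_\dR(X_k)\to\Ext^\bullet_\DD(\LL_k^p,\LL_k^p)$ is an isomorphism, and so the last assumption follows from~\eqref{action}. We obtain (2), and we obtain (1) at the points $pa$. These points are Zariski dense, so (1) holds identically. Now (3) follows from~\eqref{inverse} and its analogue for $Y$.

Fix $b$ with $P(b)\neq0$. By Poincar\'e duality there is a class $\beta\in H^\bullet(X,\QQ)$ such that
$$\frac1{n!}P(a)\,q_Y(c(a)-c(b))=\int_Yu(e^a)e^{-c(b)}=\int_Xe^{a-b}\beta.$$
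The left side vanishes to order $n$ at $a=b$. Hence only the term of degree $n$ survives on the right, and $P(a)q_Y(c(a)-c(b))=\beta_0(b)q_X(a-b)$ for a number $\beta_0(b)$. Exchanging $a$ and $b$, we see that $\gamma=P(b)\beta_0(b)$ is constant. It is not zero, since $c$ is dominant.
\qed

\begin{corollary}\label{point}
If $X$ or $Y$ satisfies $(*)$, then $P$ is constant, $c$ is linear, and $u$ takes the class of a point to a multiple of the class of a point.
\end{corollary}
\proof
By (3), the first two assertions are symmetric in $X$ and $Y$. So assume that $Y$ satisfies $(*)$. Then spheres give linear coordinates on $\NS(Y)_\QQ$. By (2), the coordinates of $c(pa)$ are rational functions with integral values on a lattice. Such a function is a polynomial: this is elementary in one variable, and in general one restricts to a sufficiently general line in the lattice. Thus $c$ is polynomial. By (4), $P(a)$ divides the polynomial $q_X(a-b)$. The part of degree $n$ in $b$ of this polynomial does not depend on $a$, so $P$ is constant.

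If $n=1$, then $c$ has degree at most one by definition. Let $n\ge2$. Differentiate (4) with respect to $b$ at $b=0$:
$$P^2\,dq_Y(c(a))\circ dc(0)=\gamma\,dq_X(a).$$
The map $dc(0)$ is invertible by (3). It follows that $dq_Y(t^{-1}c(ta))$ does not depend on $t$. By the Hodge index theorem, the Hessian of $q_Y$ at an ample class is nondegenerate. Hence $dq_Y$ is generically finite, and $c(ta)=tc(a)$ for general $a$. We proved that $c$ is linear. Finally, the terms of degree $n$ in (1) give $u(a^n)=Pc(a)^n$.
\qed

\section{Complete subvarieties of cotangent bundles}\label{complete}
\subsection{Proper correspondences.}\label{chains}
Let $M$ be a smooth connected quasi-projective variety over an algebraically closed field of any characteristic. We call a closed subset $T\subset M\times M$ a \emph{proper correspondence} if both its projections are proper. This class is closed under transposition and composition. Let $F$ be a complete integral subvariety of $M$, defined over an algebraically closed extension of the ground field. We call $F$ \emph{admissible} if it contains a generic point of $M$ over the ground field, and $F\times F$ lies in a proper correspondence defined over the ground field. A generic point is admissible. Let $d(M)$ be the largest dimension of an admissible subvariety. The following lemma is a variant of Campana's construction of quotients~\cite{Ca}.

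\begin{lemma*}
There is an irreducible proper correspondence $\RR$ with the following properties.
\begin{enumerate}
\item Let $T$ be a proper correspondence such that, for every $z$, the set $T(z)$ is connected and contains $z$. Then $\RR$ contains all components of $T$ which dominate the first factor.
\item Every automorphism of $M$ preserves $\RR$.
\item In characteristic zero there are a dense open $M^\circ\subset M$ and a smooth proper morphism $\rho:M^\circ\to Z^\circ$ with connected fibres of dimension $d(M)$, such that $\RR$ is the closure of $M^\circ\times_{Z^\circ}M^\circ$.
\end{enumerate}
\end{lemma*}
\proof
Take an admissible $F$ of dimension $d(M)$ and a proper correspondence $T_0\supset F\times F$. Choose a projective compactification $\overline M$, and take the closure of $[F]$ over the ground field in the Hilbert scheme of $\overline M$. All members of this family are connected. By flatness, the square of any member lies in the closure of $T_0$. Since $T_0$ is closed in $M\times\overline M$, a member which meets $M$ lies in $M$. Let $Z$ be the variety of such members, and let $U\to Z$ be the universal family. Then $U$ is irreducible, and $e:U\to M$ is proper and surjective. Let $\RR\subset T_0$ be the image of $U\times_ZU$. It is closed and irreducible, and $\RR(z)$ is connected and contains $z$.

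Let $T$ be as in (1). We claim that $T(F)=F$. The set $B=T(F)$ is complete and connected, and it contains $F$. The members which meet $B$ form a complete subset of $Z$. Suppose that this subset contains an irreducible complete curve through $[F]$. The members over this curve sweep out a complete irreducible variety $F^+\supset F$ of dimension $d(M)+1$. The square of $F^+$ lies in a composition of $T$, its transpose, and three copies of $\RR$. Thus $F^+$ is admissible, a contradiction.

Hence the fibre of $U$ over $[F]$ is a connected component of $e^{-1}(B)$. In particular, $e$ is generically finite. The finite part of its Stein factorization is universally open and closed, since $M$ is normal. Therefore every connected component of $e^{-1}(B)$ maps onto $B$, and the claim follows. Since $F$ contains a generic point of $M$, we get (1).

For (2), apply (1) to the image of $\RR$ under an automorphism. For (3), apply the claim to $T=\RR$. A member which meets $F$ has the same support and the same Hilbert polynomial as $F$, so it equals $F$. In characteristic zero it follows that $e$ is birational, and by Zariski's main theorem it is an isomorphism near $F$. It remains to shrink $Z$.
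\qed

\begin{thm}\label{splitting}
Let $X$ be a smooth projective complex variety with $d(T^*X)>0$. Then the tangent bundle of a finite \'etale cover of $X$ has a nonzero trivial direct summand. In particular, $X$ does not satisfy $(*)$.
\end{thm}
\proof
Put $M=T^*X$ and $d=d(M)$. Let $\pi:M\to X$ be the projection, $\lambda$ the Liouville form, and $\omega=d\lambda$. Take $\RR$ and $\rho$ from Lemma~\ref{chains}, and let $F$ be a general fibre of $\rho$. The map $\pi$ is affine, so it is finite on $F$. The form $\lambda_{|F}$ is closed, because $F$ is projective. Thus $F$ is isotropic, and $\omega$ embeds $T_F$ as a subbundle in the trivial conormal bundle of $F$. By adjunction $\det T_F$ is trivial. Hence $T_F$ is trivial, and $F$ is an abelian variety, as in the Arnold--Liouville theorem.

\subsubsection{} We split the tangent bundle of $X$ by averaging $\lambda$ along the fibres of $\rho$. Let $H$ be a very ample class, and let $\Sigma\subset X$ be the intersection of $d$ general divisors of this class. Then $\pi^{-1}\Sigma$ meets $F$ transversally in $\nu>0$ points. They define local analytic sections $\sigma_1,\dots,\sigma_\nu$ of $\rho$. Put
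$$\mu=\frac1\nu\,\rho^*\sum_j\sigma_j^*\lambda.$$
Up to the factor $\nu$, this form is the trace of $\pr_2^*\lambda$ along the first projection of $\RR\cap(M\times\pi^{-1}\Sigma)$, where we keep the dominant components and resolve their singularities. This projection is proper and generically finite. Hence $\mu$ is regular on the whole of $M$.

Scaling preserves $\RR$ and $\pi^{-1}\Sigma$. Therefore $\mu$, like $\lambda$, has weight one and vanishes on the Euler vector field. In local coordinates a form of weight one is $\sum b_{ij}(x)\xi_idx_j+\sum a_i(x)d\xi_i$, and the second condition gives $a_i=0$. The matrix $(b_{ij})$ defines an endomorphism $B$ of $T_X$.

Define $\tilde B\in\End T_M$ by $d\mu(v,w)=\omega(\tilde Bv,w)$. This endomorphism is self-adjoint with respect to $\omega$. The formula for $\mu$ shows that $\tilde B$ preserves $\ker d\pi=\pi^*\Omega^1_X$, acts on it by the transpose of $B$, and induces $B$ on the quotient $\pi^*T_X$. Thus the characteristic polynomial of $\tilde B$ is the square of that of $B$.

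We compute this polynomial along $F$. Since $d\mu$ comes from $Z^\circ$, the map $\tilde B$ kills $T_F$, and its image lies in $T_F^\perp$. The bundle $T_F^\perp$ is generated by the Hamiltonian fields of local functions on $Z^\circ$. For two such fields $v$ and $w$, the vectors $d\rho(v)$, $d\rho(w)$ and the number $\omega(v,w)$ are constant along the complete variety $F$. So $d\sigma_jd\rho(v)$ is congruent to $v$ modulo $T_F$, and similarly for $w$. It follows that $d\mu(v,w)=\omega(v,w)$, that is, $\tilde B$ induces the identity on $T_F^\perp/T_F$. We proved that the characteristic polynomial of $B$ is $t^d(t-1)^{n-d}$. The generalized eigenspaces give a decomposition
$$T_X=T_0\oplus T_1,\qquad\mathrm{rk}\,T_0=d.$$

\subsubsection{} At a general point of $F$ the space $d\pi(T_F)$ has dimension $d$ and is killed by $B$, so it equals $T_0$. Hence $T_0$ is a regular foliation, and $G=\pi(F)$ is a compact leaf. In particular, $G$ is smooth. We claim that $F\to G$ is \'etale.

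Otherwise the ramification formula gives $K_G\cdot H^{d-1}<0$, and $G$ is uniruled~\cite{MM}. Then through a general point $x\in X$ there is a rational curve $f:\PP^1\to X$ which lies in the leaf. Let $\mathcal N\subset f^*T_X$ be the saturation of $T_{\PP^1}$. It has positive degree. For a general $\xi\in T_x^*X$, the fibre $F$ through $\xi$ is finite and flat over this leaf. So a finite cover of $f$ lifts to a curve in $F$ through $\xi$. The lift is a section of the pullback of $\Omega^1_X$, and it vanishes on the pullback of $\mathcal N$ by degree reasons. Thus a general $\xi$ annihilates a fixed line in $T_xX$, which is absurd.

\subsubsection{} The general leaves are disjoint members of an algebraic family, so they have trivial holonomy. By Pereira's theorem~\cite{Pe}, if a holomorphic foliation of a compact K\"ahler manifold has one compact leaf with finite holonomy, then all its leaves are compact with finite holonomy. By Reeb stability, every leaf has a saturated neighborhood with a finite \'etale cover on which $T_0$ is tangent to a proper submersion onto a ball. The complement $T_1$ lifts holomorphic vector fields from the ball. After shrinking, the cover is therefore a product of the ball and a general leaf $G$.

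The variety $G$ is a quotient of $\CC^d$ by a crystallographic group. Its translations define a local system of lattices in $T_G$, and the flat K\"ahler metric in the class $H$ defines a positive definite form on this local system. Both are intrinsic, and both are constant along the ball. They agree on overlaps along general leaves, hence everywhere. We get a local system of lattices in $T_0$, whose local sections are holomorphic, with an invariant positive definite form. Its monodromy is finite. Thus $T_0$ becomes trivial on a finite \'etale Galois cover $X'\to X$.

In particular, $H^0(X',\Omega^1)\neq0$. The pullback of an ample class from the Albanese variety of $X'$ is nonzero, nef, and vanishes on $\pi_2(X')=\pi_2(X)$. The sum of its conjugates descends to a class which violates $(*)$.
\qed

\section{Reconstruction}\label{reconstruction}
In this section $X$ and $Y$ are partners, and $X$ satisfies $(*)$. Let $W$ and $W'$ be the supports of $K_k$ and $K'_k$. Recall that $K^i$ are the cohomology modules of $K$. Let $E_i=K'\circ K^i$ be the kernel of the functor $\Phi^{-1}\Phi_{K^i}$. By~\ref{spread}, it is coherent and defined over $R$.

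\begin{prop}\label{truncation}
For a general closed point $z\in T^*X_k$, the complex $\Phi_{E_i}(\delta_z)$ has finite support.
\end{prop}
\proof
Put $M=T^*X_k$, and let $T$ be the composition of $W$ and $W'$. By~\ref{supports}, it is a proper correspondence. The complex $\Phi(\delta_z)$ is indecomposable, so $W(z)$ is connected and nonempty by~\eqref{fibre}. The same is true for $W'$. Hence $T(z)$ is connected. It contains $\supp\Phi^{-1}\Phi(\delta_z)=\{z\}$. Since $\supp K^i_k\subset W$, it also contains the support of $\Phi^{-1}\Phi_{K^i}(\delta_z)$. Thus $\supp E_{i,k}\subset T$.

Call a subvariety of $M\times M$ dominant if it dominates the first factor. By Lemma~\ref{chains}, the dominant components of $\supp E_{i,k}$ lie in a proper correspondence $\RR$ which is invariant under scaling. We have to show that they have dimension $2n$.

Let $C$ be a component of $\supp E_{i,k}$. If $C$ is not dominant, then no component of $C^\infty$ is dominant, because $C^\infty$ projects into $\pr_1(C)^\infty$. If $C$ is dominant, then $C^\infty\subset\RR$. Moreover, $C^\infty$ maps onto $M$, since the closure of the family $tC$ in $\RR\times\mathbb A^1$ is proper over $M\times\mathbb A^1$. Suppose that some dominant $C$ has dimension greater than $2n$. By Lemma~\ref{limits}(1), $\Ch(E_i)_k$ has a dominant component of dimension greater than $2n$, and this component lies in $\RR$.

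We may assume that the components of $\Ch(E_i)$ correspond to those of $\Ch(E_i)_k$, with the same dimensions and the same dominance and properness of the projections. We obtain a dominant proper correspondence $C_0$ of dimension greater than $2n$ on the complex variety $T^*X$. Consider the geometric generic fibre of the second projection of $C_0$ onto its image. A component of this fibre is complete, has positive dimension, and contains a generic point of $T^*X$. Its square lies in the composition of $C_0$ with its transpose. Thus $d(T^*X)>0$, which contradicts Theorem~\ref{splitting}.
\qed

\begin{thm}\label{graph}
There is an irreducible closed subvariety $\Gamma\subset T^*X\times T^*Y$ which is proper and birational over both factors, and on which the two symplectic forms agree.
\end{thm}
\proof
We first work over $k$. Take a general $z\in T^*X_k$. By Proposition~\ref{truncation}, the Chern character of $\Phi_{E_i}(\delta_z)$ is a multiple of the class of a point. By Corollary~\ref{point}, the same is true for
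$$\Phi_{K^i}(\delta_z)\cong\Phi(\Phi_{E_i}(\delta_z)).$$
By~\ref{supports}, the left side is a single $\OO$-coherent module. Its Hilbert polynomial is constant, so it has finite length. Since $W=\cup_i\supp K^i_k$, the set $W(z)$ is finite. It is connected, hence it is one point $w(z)$.

Suppose that $w(z)=w(z')=w$. All composition factors of the cohomology modules of $\Phi(\delta_z)$ and $\Phi(\delta_{z'})$ are $\delta_w$. So there is a nonzero map from the top cohomology of the first complex to the bottom cohomology of the second. It gives $\Ext^\bullet(\delta_z,\delta_{z'})\ne0$, and $z=z'$. We proved that $W$ has a component $\Gamma_k$ of dimension $2n$ which is proper and generically bijective over both cotangent bundles.

Choose $i$ such that $\Gamma_k$ is a component of $\supp K^i_k$. Its codimension is $2n$. Since $\DD$ is an Azumaya algebra over a regular scheme, $\Gamma_k$ lies in the support of $\mathscr Ext^{2n}(K^i_k,\DD)$. In characteristic zero, the characteristic variety of $\mathscr Ext^{2n}(K^i,\DD)$ has codimension at least $2n$~\cite[2.6.7]{HTT}, so this module is holonomic. By Lemma~\ref{limits}(2), the degree of $\Gamma_k$ is bounded independently of $R\to k$, and $\Gamma_k$ is Lagrangian. As kernels are right modules along $X$, the last statement refers to the difference of the two symplectic forms.

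Geometrically integral subvarieties of bounded degree are parametrized by a scheme of finite type over $R$. Those which are Lagrangian, proper and generically bijective over both factors form a constructible subset. Its image contains all closed points of $\Spec R$, and hence the generic point. This gives $\Gamma$ over $\CC$, where a generically bijective morphism is birational.
\qed

\begin{corollary}
The varieties $X$ and $Y$ are stably birational and have the same Hodge numbers.
\end{corollary}
\proof
The first assertion holds since $T^*X$ is birational to $X\times\mathbb A^n$. A resolution of $\Gamma$ is proper and birational over both cotangent bundles, and the pullbacks of their volume forms agree. By the change of variables formula in motivic integration~\cite{DL}, the Hodge--Deligne polynomials of $T^*X$ and $T^*Y$ are equal. They are the Hodge polynomials of $X$ and $Y$ multiplied by that of $\mathbb A^n$.
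\qed

\begin{thm}
If $X$ is not uniruled, then $X\cong Y$.
\end{thm}
\proof
The dominant rational map $T^*Y\dashrightarrow X$ given by $\Gamma$ contracts the general cotangent space of $Y$. Hence it factors through a generically finite map $Y\dashrightarrow X$. This map is birational, because $\CC(X)$ is algebraically closed in $\CC(T^*X)$. Choose a smooth projective variety $S$ with compatible birational morphisms $f:S\to X$ and $g:S\to Y$.

Over a common open subset, take \'etale coordinates $x_j$ and the dual coordinates $\xi_j$ on $T^*X$ and $\eta_j$ on $T^*Y$. The functions $\eta_j-\xi_j$ Poisson commute with all $x_i$, so they depend on $x$ only. Thus $\Gamma$ is the closure of the graph of $\xi\mapsto\xi+\theta$ for a rational $1$-form $\theta$.

Apply the valuative criterion of properness to $\Gamma$ and to the local ring of a prime divisor on $S$. It says that a rational form $\xi$ is a regular section of $f^*\Omega^1_X$ along this divisor if and only if $\xi+\theta$ is a regular section of $g^*\Omega^1_Y$. Taking $\xi=0$, we see that $\theta$ is such a section, and so the two bundles have the same sections along every divisor. Hence $f^*\Omega^1_X\cong g^*\Omega^1_Y$.

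Let $h:\PP^1\to S$ be contracted by $g$. Then $h^*f^*T_X$ is trivial, and there are no nonzero maps to it from $T_{\PP^1}$. So $f$ contracts $h$ as well. Since $Y$ is smooth, the fibres of $g$ are rationally chain connected~\cite{HM}. It follows that $f$ factors through $g$. By symmetry, $g$ factors through $f$, and $X\cong Y$.
\qed

\end{document}
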